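# The bielliptic class on $\mathcal M_g$ is nontautological exactly for $g=12$ and $g\ge 14$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine for which $g$ the cohomology class of the bielliptic locus in $\mathcal M_g$ is tautological, and we find all linear relations among the classes of the $d$-elliptic loci. This gives the first nontautological algebraic classes on $\mathcal M_{14}$ and $\mathcal M_{15}$. We also prove the conjecture of García, Greer and Iribar López on the span of the Noether–Lefschetz cycles in $\mathcal A_g$.

## 1. Introduction

We work over $\mathbb C$. Moduli spaces are stacks, cohomology has complex coefficients, and "tautological" refers to cohomology. Let $\mathrm{Mod}_k\supset S_k$ be the spaces of modular forms and cusp forms of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$. We write $a_d(F)$ for Fourier coefficients, $E_k$ for the Eisenstein series, and $\Delta=\sum\tau(d)q^d$.

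Let $\mathcal H_{g,m,d}$ be the stack of smooth pointed curves $(C,y_1,\dots,y_{2m})$ of genus $g$ with a degree $d$ map $f$ to a genus one curve, such that $f(y_{2i-1})=f(y_{2i})$ for all $i$. It is finite over $\mathcal M_{g,2m}$ and defines a class
$$[\mathcal H_{g,m,d}]\in H^{2(g+m-1)}(\mathcal M_{g,2m}).$$
For $d=2$ this is a positive multiple of the class of the irreducible bielliptic locus $\mathcal B_{g,0,2m}$. Put $\mathcal B_g=\mathcal B_{g,0,0}$.

### Known results

Extending the example of Graber and Pandharipande [GP], van Zelm [vZ] proved that the closure of $\mathcal B_{g,0,2m}$ is nontautological for $g\geq2$ and $g+m\ge12$. He proved the stronger statement that $[\mathcal B_{g,0,2m}]$ itself is nontautological when $g+m=12$.

Arena, Canning, Clader, Haburcak, Li, Mok and Tamborini [A+] proved the stronger statement for even $g+m\ge16$. Using other cycles as well, they found nontautological algebraic classes on $\mathcal M_g$ for all $g\ge16$. Faro and Tamborini [FT] found such classes on $\mathcal M_{g,n}$ when $2\le g\le12$ and $2g+n\ge24$, and when $g\geq 13$ and $2g+n\ge32$.

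Lian [Li] conjectured that the closure of the locus of degree $d\geq2$ covers of curves of a fixed positive genus is nontautological for large $g$. For genus one targets he proved this assuming $a_d(\Delta^2)\ne0$.

Let $\mathcal N_{g,d}\to\mathcal A_g$ parametrize principally polarized abelian varieties with a degree $d$ homomorphism from an elliptic curve. García, Greer and Iribar López [GGI] recently proved the following theorem. It was obtained independently by Yao [Ya] and by Cheek, Tamura and Xia (see [GGI]).

**Modularity theorem.** *For $g\ge2$, the series*
$$\Theta_g=\frac{(-1)^g}{24}\lambda_{g-1}+\sum_{d\ge1}[\mathcal N_{g,d}]\,q^d$$
*lies in $H^{2g-2}(\mathcal A_g)\otimes\mathrm{Mod}_{2g}$.*

It is deduced in [GGI] that $[\mathcal B_g]=0$ for $g\le11$ and $g=13$. It is also conjectured there that the coefficients of $\Theta_g$ span a space of dimension $\dim\mathrm{Mod}_{2g}$. This is proved there for $g\le7$, for $g=12$, and for even $g$ with $16\le g\le6000$.

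### New results

**Theorem A.** *If $g\ge3$, $m\ge0$ and $g+m\ge14$, then $[\mathcal B_{g,0,2m}]$ is nontautological on $\mathcal M_{g,2m}$. Consequently, $[\mathcal B_g]\in H^{2g-2}(\mathcal M_g)$ is nontautological if and only if $g=12$ or $g\ge14$.*

The new cases are $g+m=14$ and all odd $g+m\ge15$. Theorem A follows from a more precise statement.

**Theorem B.** *Let $g\ge3$, $m\ge0$, $g+m\ge14$ and $n\ge2m$. Let $F\in S_{2g+2m}$ satisfy $a_1(F)=0$. Then there is a linear form on $H^{2(g+m-1)}(\mathcal M_{g,n})$ that vanishes on tautological classes and takes the pullback of $[\mathcal H_{g,m,d}]$ to $a_d(F)$ for every $d$.*

**Corollary C.**

1. *For every $g\ge2$, the classes $[\mathcal H_{g,0,d}]$ with $2\le d\le\dim S_{2g}$ form a basis of the span of all the $[\mathcal H_{g,0,d}]$.*
2. *For $d\ge2$ and $g\ge6d+2$, the class $[\mathcal H_{g,0,d}]$ is nontautological. In particular, Lian's conjecture holds unconditionally for genus one targets.*
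3. *If $g\ge2$ and $2g+n\ge24$, then $\mathcal M_{g,n}$ carries a nontautological algebraic class, except possibly for $(g,n)=(13,0)$ and $(13,1)$.*

**Theorem D.** *For every $g\ge2$, the coefficients of $\Theta_g$ span a space of dimension $\dim\mathrm{Mod}_{2g}$.*

The proof of Theorem B does not use the modularity theorem. We do not decide the two exceptional cases in Corollary C(3). Nor do we treat the remaining pointed bielliptic classes with $g=2$ or $g+m=13$.

### Method

We realize all cusp forms of weight $2g+2m-12$ by cycles with local coefficients on $\mathcal A_2$ (§5). Restriction from $\mathcal A_3$ to $\mathcal A_1\times\mathcal A_2$ multiplies these forms by $\Delta$. The resulting functionals kill certain cup products (§6), which lets us transfer them to $\mathcal M_{3,n}$ (§7) and then to every genus (§8). Theorem D is a simpler instance of the first step (§4).

Several ideas are borrowed. Boundary classes are controlled by the self-intersection formula, as in [GP, vZ]. Hecke equivariance with constant coefficients appears in [GGI]. The boundary corrections in §§4–5 are modelled on the capped cycles of Hirzebruch–Zagier and Funke–Millson [FM], also used in [Ya]. Gysin maps with local coefficients on $\mathcal A_2$ were studied by Petersen [P2]. The calculus in §7 is that of Kawazumi and Morita [KM].

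## 2. Special cycles

### 2.1. Notation

Let $\Lambda$ be a unimodular symplectic lattice of rank $2h$. Let $\mathfrak H(\Lambda)$ be the Siegel space of complex structures $J$ on $\Lambda_{\mathbb R}$ for which $\langle\cdot,J\cdot\rangle$ is symmetric and positive definite. Then $\mathcal A_h=[\mathrm{Sp}(\Lambda)\backslash\mathfrak H(\Lambda)]$. Tensor constructions on lattices are understood to be complexified, and representations are regarded as local systems.

Let $\pi:\mathcal X_h\to\mathcal A_h$ be the universal family, with fibre powers $\mathcal X_h^m$ and Hodge bundle $\mathbb E_h$. Let $\theta\in H^2(\mathcal X_h)$ be the symmetric theta class that is trivial on the zero section. It satisfies $[n]^*\theta=n^2\theta$, and the zero section has class $\theta^h/h!$ (see [Ha]).

A *plane* is a rank two sublattice $L\subset\Lambda$, not necessarily primitive, on which the form is nonzero. Choose a basis $u,v$ with $\langle u,v\rangle>0$, and put
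$$\deg L=\langle u,v\rangle,\qquad w_L=u\wedge v=u\otimes v-v\otimes u,$$
$$\mathfrak H_L=\{J: JL_{\mathbb R}=L_{\mathbb R}\}=\mathfrak H(L)\times\mathfrak H(L^\perp).$$
Then
$$\mathcal N_{h,d}=\Big[\mathrm{Sp}(\Lambda)\Big\backslash\coprod_{\deg L=d}\mathfrak H_L\Big].$$
The map $\nu:\mathcal N_{h,d}\to\mathcal A_h$ is finite and unramified of codimension $h-1$. The elliptic curve $E=L_{\mathbb R}/L$ defines $\varepsilon:\mathcal N_{h,d}\to\mathcal A_1$. For $h=1$ the map $\nu$ has degree $\sigma_1(d)$, and $\nu_*\varepsilon^*$ is the Hecke operator $T_d$ on $H^*(\mathcal A_1,\mathrm{Sym}^r)$.

The dual of $E\to A=\Lambda_{\mathbb R}/\Lambda$ is
$$f_L:A\to E^\vee=\mathrm{Hom}(L,\mathbb R/\mathbb Z),\qquad x\mapsto\langle x,\cdot\rangle.$$
Let $\mathcal K_{h,m,d}$ be the $m$-th fibre power of $\ker f_L$ over $\mathcal N_{h,d}$. It is finite over $\mathcal X_h^m$. If $\mathrm{aj}:\mathcal M_{g,2m}\to\mathcal X_g^m$ is given by the divisors $y_{2i-1}-y_{2i}$, then
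$$[\mathcal H_{g,m,d}]=\mathrm{aj}^*[\mathcal K_{g,m,d}].\tag{1}$$
Indeed, the fibre product is $\mathcal H_{g,m,d}$. The conormal space of $\mathfrak H_L$ at a Jacobian consists of products of the differential pulled back from the elliptic curve with other differentials. It therefore injects into $H^0(C,K_C^2)$, so the Torelli map on $\mathcal M_g$ is transverse to $\nu$. The conditions $f(y_{2i-1})=f(y_{2i})$ then cut out a product of reduced divisors in each fibre.

We use Gysin maps with coefficients. For a proper map $f:Z\to X$ of smooth stacks of codimension $k$, and a constructible sheaf $\mathcal F$ on $X$, tensoring the trace $Rf_*\mathbb C\to\mathbb C[2k]$ with $\mathcal F$ gives
$$f_*:H^i(Z,f^*\mathcal F)\to H^{i+2k}(X,\mathcal F).$$
Suppose we pull $f_*\alpha$ back to a smooth stack $T$ and map the coefficients to a local system. By proper base change, the result is computed as usual: restrict $\alpha$ to $Z\times_XT$, cap with the refined intersection class [Fu, Chapters 6 and 19], and push forward.

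### 2.2. Hecke operators

The Hecke operators of weight $k$ act on $q$-series by $a_d\mapsto a_{pd}+p^{k-1}a_{d/p}$, for $p$ prime.

**Lemma 2.1.** *Let $h\ge2$, let $\alpha\in H^i(\mathcal A_1,\mathrm{Sym}^r)$ be a Hecke eigenclass, and let $\mathrm{pr}:\mathrm{Sym}^r\Lambda\otimes(\wedge^2\Lambda)^{\otimes c}\to U$ be a quotient representation. Put*
$$Y_d=\nu_*\mathrm{pr}(\varepsilon^*\alpha\otimes w_L^{\otimes c})\in H^{i+2h-2}(\mathcal A_h,U).$$
*The space of series $\sum_{d\ge1}\ell(Y_d)q^d$, where $\ell$ ranges over linear forms, is stable under the Hecke operators of weight $k=2h+2c+r$.*

*Proof.* Represent $\alpha$ by a closed form. For each plane $L$ this gives a form $\alpha_L$ on $\mathfrak H(L)$ with values in $\mathrm{Sym}^rL$. The class $Y_d$ is represented by the invariant current $\sum_{\deg L=d}\mathsf c_L$, where
$$\mathsf c_L=[\mathfrak H_L]\wedge\mathrm{pr}(\alpha_L\otimes w_L^{\otimes c}).$$

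Consider the lattices $p\Lambda\subset\Lambda'\subset\Lambda$ with $\Lambda'/p\Lambda$ Lagrangian. Each is the image of $\Lambda$ under a symplectic similitude with multiplier $p$. Transporting invariant currents by these similitudes and summing over $\Lambda'$ defines an operator $\mathsf T$ on cohomology. The class $\mathsf TY_d$ is represented by $\sum_{\deg L=pd}n(L)\mathsf c_L$, where $n(L)$ counts the $\Lambda'$ containing $L$.

If the image of $L$ in $\Lambda/p\Lambda$ has dimension $s$, then $n(L)=\prod_{j=1}^{h-s}(1+p^j)$. The number $o(L)$ of planes containing $L$ with index $p$ is $0,1,p+1$ for $s=2,1,0$ respectively. With $n_0=\prod_{j=1}^{h-2}(1+p^j)$, this gives
$$n(L)=n_0\big(1+p^{h-1}o(L)+p^{2h-1}\mathbf 1_{L\subset p\Lambda}\big).$$
If $T_p\alpha=t_p\alpha$, it follows that
$$\mathsf TY_d=n_0\big(Y_{pd}+p^{h-1+c}t_pY_d+p^{k-1}Y_{d/p}\big).$$
So $Y_{pd}+p^{k-1}Y_{d/p}$ is the image of $Y_d$ under an operator independent of $d$. ∎

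### 2.3. The boundary

Let $h\geq 2$, and write $\Lambda=\Lambda_0\oplus\Lambda_1$ orthogonally, with $\Lambda_0=\mathbb Ze\oplus\mathbb Ze'$ and $\langle e,e'\rangle=1$.

Let $\mathcal A_h'=\mathcal A_h\cup\mathcal D$ be the partial compactification by degenerations of torus rank one [Mu, FC]. Both $\mathcal A'_h$ and $\mathcal D$ are smooth. There is a map $b:\mathcal X_{h-1}\to\mathcal A_h'$, an étale double cover of $\mathcal D$, whose normal bundle has class $-2\theta$. For a period matrix $\left(\begin{smallmatrix}z_0&z^t\\ z&\Omega\end{smallmatrix}\right)$, local coordinates at the boundary are $q_0=\exp(2\pi iz_0)$, $z$ and $\Omega$. The monodromy $N$ around $\mathcal D$ fixes $e$ and $\Lambda_1$ and sends $e'$ to $e'+e$.

For $x\in\Lambda_{1,\mathbb R}$, define a symplectic map $n_x$ by
$$e\mapsto e,\qquad e'\mapsto e'+x,\qquad v\mapsto v+\langle x,v\rangle e\quad(v\in\Lambda_1).$$
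Every $J$ is uniquely of the form $n_x(J_0\oplus J_1)n_x^{-1}$ with $J_i\in\mathfrak H(\Lambda_i)$. The pair $(x,J_1)$ is equivalent to $(z,\Omega)$ and gives the point of $\mathcal X_{h-1}$. The entry $z_0$ differs from the period $\tau_0$ of $J_0$ by a function of $(x,J_1)$.

**Lemma 2.2.** *Fix $d$. For $(x,J_1)$ in a compact set and $|q_0|$ sufficiently small, only finitely many $\mathfrak H_L$ with $\deg L=d$ occur. Each is of one of two types.*

- *Type I: $L_{\mathbb Q}$ is spanned by $e$ and $e'+u$ for some $u\in\Lambda_{1,\mathbb Q}$, and $\mathfrak H_L=\{x=u\}$.*
- *Type II: $L=\{v+\chi(v)e:v\in\bar L\}$ for a plane $\bar L\subset\Lambda_1$ of degree $d$ and some $\chi\in\mathrm{Hom}(\bar L,\mathbb Z)$, and $\mathfrak H_L=\{J_1\in\mathfrak H_{\bar L},\ \langle x,\cdot\rangle|_{\bar L}=\chi\}$.*

*Proof.* Using $N$, assume $|\mathrm{Re}\,\tau_0|\le1$, and put $y=\mathrm{Im}\,\tau_0$. The metric of $J$ is uniformly comparable to the orthogonal sum in which $|e|^2=1/y$, $|e'|^2=y$ and $\Lambda_1$ has a fixed metric. If $J\in\mathfrak H_L$, then $|w_L|=d$. Write
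$$w_L=s\,e\wedge e'+e\wedge v+e'\wedge v'+w_1$$
with $s\in\mathbb Z$, $v,v'\in\Lambda_1$ and $w_1\in\wedge^2\Lambda_1$ integral. Then $w_1$ is bounded, and $v'=0$ for large $y$. The equation $w_L\wedge w_L=0$ now gives $sw_1=0$. If $s\ne0$, then $s=d$ and $L$ is of type I. If $s=0$, then $L\subset e^\perp$ is of type II.

The equations for $\mathfrak H_L$ express that $J_0\oplus J_1$ preserves $n_x^{-1}L_{\mathbb R}$. They bound $u$ and $\chi$, which proves finiteness. ∎

These equations do not involve $q_0$. Hence the normalization $\mathcal N'_{h,d}$ of $\mathcal A_h'$ in $\mathcal N_{h,d}$ is smooth: locally it is obtained from these submanifolds by taking roots of $q_0$. Its boundary is a disjoint union of divisors of the two types.

The map $\varepsilon$ extends to $\mathcal N'_{h,d}\to\overline{\mathcal A}_1$. It sends type I to the cusp and type II into $\mathcal A_1$. Since $N$ fixes every plane of type II, those branches are unramified and transverse to $\mathcal D$. Thus
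$$b^*[\mathcal N'_{h,d}]=[\mathcal K_{h-1,1,d}]+(\text{a combination of torsion multisections}).\tag{2}$$

### 2.4. Products

The product map extends to $\iota:\overline{\mathcal A}_1\times\mathcal A_{h-1}\to\mathcal A_h'$. It is transverse to $\mathcal D$ and meets it along the zero section.

**Lemma 2.3.** *The fibre product of $\iota$ and $\mathcal N'_{h,d}$ is the disjoint union of the following smooth pieces.*

- *(a) The planes $L\subset\Lambda_0$ give a cover of $\overline{\mathcal A}_1\times\mathcal A_{h-1}$ of degree $\sigma_1(d)$. The excess bundle is the pullback of $\mathbb E_1^\vee\boxtimes\mathbb E_{h-1}^\vee$.*
- *(b) The planes $L\subset\Lambda_1$ give $\overline{\mathcal A}_1\times\mathcal N_{h-1,d}$. The excess bundle is $\mathbb E_1^\vee\boxtimes\varepsilon^*\mathbb E_1^\vee$.*
- *(c) The remaining planes are graphs of orientation-preserving injections $\varphi:\bar L\to\Lambda_0$ of index $d_0$, where $\bar L\subset\Lambda_1$ has degree $d_1$ and $d_0+d_1=d$. This part of the intersection is transverse. It is a finite étale cover of $\mathcal N_{h-1,d_1}$, whose sheets correspond bijectively to the index $d_0$ sublattices $d_0\varphi^{-1}(\Lambda_0)\subset\bar L$.*

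*Proof.* If $J_0\oplus J_1$ preserves $L_{\mathbb R}$, both projections of $L_{\mathbb R}$ are complex linear, so each is zero or injective. This gives the three cases. By Lemma 2.2, only (a) and (b) reach the boundary.

The normal bundle of $\iota$ is $\mathbb E_1^\vee\boxtimes\mathbb E_{h-1}^\vee$, with fibre coordinate $z$ also at the cusp. In (a), $\mathfrak H_L$ is $\{z=0\}$. In (b), it is given by the condition that $J_1$ preserve $L_{\mathbb R}$ and the linear condition $z\in\mathrm{Lie}(\ker f_L)$. This identifies the excess bundles.

In (c), the intersection is given, also to first order, by $J_1\in\mathfrak H_{\bar L}$ and $J_0=\varphi J_1\varphi^{-1}$. It therefore is smooth of codimension $h-1$. Finally, $\mathrm{SL}(\Lambda_0)$ acts freely on the maps $\varphi$, and the stated sublattices classify the orbits. ∎

## 3. A lemma on modular forms

Put $D=q\,d/dq$ and $G_2=-\frac1{24}+\sum\sigma_1(n)q^n$. Let $\mathrm{QM}_k$ be the space of quasimodular forms of weight $k$. The Serre derivative $\vartheta=D+2kG_2$ maps $\mathrm{Mod}_k$ to $\mathrm{Mod}_{k+2}$. See [Za, §5] for the standard facts used below.

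**Lemma 3.1.**

1. *For even $k\ge6$, the form $\vartheta E_{k-2}$ generates $\mathrm{Mod}_k$ as a Hecke module.*
2. *Let $c\ge1$ and $k=2c+14$. If $R\in\Delta\cdot D^cG_2+D(\mathrm{QM}_{k-2})$, then the Hecke module generated by $R$ contains $S_k$.*

*Proof.* The space $\mathrm{QM}_k$ has a basis consisting of series $D^jF$, where $F$ is $G_2$ or a modular eigenform with $a_1(F)=1$. These are Hecke eigenvectors. Their eigenvalue systems are distinct, because the eigenvalues determine all nonconstant coefficients. So the Hecke module generated by $R\in\mathrm{QM}_k$ contains every basis element that occurs in $R$.

Let $R^*$ be obtained by substituting $G_2^*=G_2+1/(8\pi y)$ for $G_2$. This substitution turns $D$ into the Maass raising operator $\delta$, whose image is orthogonal to holomorphic cusp forms. Hence a cuspidal eigenform $G\in S_k$ occurs in $R$ if and only if the Petersson product $(R^*,G)$ is nonzero.

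(1) The constant term of $\vartheta E_{k-2}$ is nonzero, so $E_k$ occurs. Unfolding $E_{k-2}$ shows that $(G_2^*E_{k-2},G)$ is a nonzero multiple of
$$\sum_n\sigma_1(n)a_n(G)n^{1-k}=\frac{L(G,k-1)\,L(G,k-2)}{\zeta(k-2)}.$$
Here $k\ge12$, so the Euler products converge absolutely and the value is nonzero.

(2) Let $\mathcal E_l(s)=\sum_{\gamma\in\Gamma_\infty\backslash\mathrm{SL}_2(\mathbb Z)}y^s|_l\gamma$, continued meromorphically in $s$. Then $G_2^*$ is a nonzero multiple of $\mathcal E_2(0)$, and
$$\delta^c\mathcal E_2(s)=(-4\pi)^{-c}(s+2)\cdots(s+c+1)\,\mathcal E_{2c+2}(s-c).$$
Unfolding gives
$$\big(\Delta\,\mathcal E_{2c+2}(s-c),G\big)=\frac{\Gamma(s+c+13)}{(4\pi)^{s+c+13}}\sum_n\frac{\tau(n)a_n(G)}{n^{s+c+13}}.$$
The Dirichlet series equals $L(1+s,\Delta\times G)/\zeta(2+2s)$, where the Rankin–Selberg $L$-function has its unitary normalization. Since $G\ne\Delta$, this $L$-function is holomorphic at $1$. It does not vanish there, by Shahidi's nonvanishing theorem on the line of real part one [Sh, Theorem 5.2]. Thus $(\Delta\,\delta^cG_2^*,G)\ne0$. ∎

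## 4. Proof of Theorem D

Let $W_h\subset\mathrm{Mod}_{2h}$ be the space of series $\ell(\Theta_h)$, where $\ell$ ranges over linear forms. We must show that $W_h=\mathrm{Mod}_{2h}$. This holds for $h=2$, because $\lambda_1\ne0$ on $\mathcal A_2$. Each $W_h$ is Hecke stable by Lemma 2.1. By Lemma 3.1(1) and induction, it suffices to prove that $\vartheta W_{h-1}\subset W_h$ for $h\ge3$.

For $\alpha\in H^{2h-2}(\mathcal A_h')$, put
$$\Upsilon(\alpha)=\int_{\overline{\mathcal A}_1}\iota^*\alpha+\frac{1}{4\,(h-1)!}\,\pi_*(\theta^{h-2}\,b^*\alpha)\ \in H^{2h-4}(\mathcal A_{h-1}).$$
Suppose $\alpha$ is the pushforward of a class $\beta$ on $\mathcal D$, and let $\beta_0$ be the pullback of $\beta$ along the zero section. The first term is $\beta_0/2$, since the cusp has two automorphisms. The second is $-\beta_0/2$, since $b^*\alpha=-2\theta\beta$ and the zero section has class $\theta^{h-1}/(h-1)!$. Hence $\Upsilon(\alpha)$ depends only on $\alpha|_{\mathcal A_h}$.

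Now take $\alpha=[\mathcal N'_{h,d}]$. By Lemma 2.3 and $\int_{\overline{\mathcal A}_1}\lambda_1=1/24$, the first term is
$$\sigma_1(d)\frac{(-1)^{h-1}}{24}\lambda_{h-2}-\frac1{24}[\mathcal N_{h-1,d}]+\sum_{\substack{d_0+d_1=d\\ d_0,d_1\ge1}}\sigma_1(d_0)[\mathcal N_{h-1,d_1}].$$
This is the coefficient of $q^d$ in $G_2\Theta_{h-1}$.

For the second term use (2). The class $\theta$ vanishes on torsion multisections. On a fibre, the divisor $\ker f_{\bar L}$ has class $\langle\cdot,u\rangle\wedge\langle\cdot,v\rangle$ for an oriented basis $u,v$ of $\bar L$. Its degree against $\theta^{h-2}$ is therefore $(h-2)!\,d$. So the second term is $\frac{d}{4(h-1)}[\mathcal N_{h-1,d}]$.

Thus $4(h-1)\Upsilon([\mathcal N'_{h,d}])=a_d(\vartheta\Theta_{h-1})$ for all $d\ge1$. A modular form of positive weight is determined by its nonconstant coefficients, so $\vartheta W_{h-1}\subset W_h$. ∎

## 5. Classes on $\mathcal A_2$

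Fix $c\ge1$. Let $\mathbb S$ be the tenth symmetric power of the standard local system on $\mathcal A_1$. Choose $\omega\in H^1_c(\mathcal A_1,\mathbb S)$ lifting the Eichler–Shimura class of $\Delta$. In $H^1(\mathcal A_1,\mathbb S)$ we have $\omega\ne0$ and $T_d\omega=\tau(d)\omega$.

In this section $\Lambda$ has rank four. Let
$$U\subset\mathrm{Sym}^{10}\Lambda\otimes(\wedge^2\Lambda)^{\otimes c}$$
be the irreducible summand of highest weight $(c+10,c)$, and let $\mathrm{pr}$ be the equivariant projection onto it. The space $U$ is spanned by the tensors $u^{10}\otimes(u\wedge v)^{\otimes c}$ with $\langle u,v\rangle=0$. Put
$$Y_d=\nu_*\mathrm{pr}(\varepsilon^*\omega\otimes w_L^{\otimes c})\in H^3(\mathcal A_2,U).$$

**Proposition 5.1.** *Every element of $S_{2c+14}$ equals $\sum_d\ell(Y_d)q^d$ for some linear form $\ell$.*

*Proof.* Write $j$ for the inclusions $\mathcal A_2\subset\mathcal A_2'$ and $\mathcal A_1\subset\overline{\mathcal A}_1$. Along $\mathcal D$, the sheaves $j_*U$ and $R^1j_*U$ are the invariants $U^N$ and the coinvariants $U_N$.

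The coefficient map $s\mapsto\mathrm{pr}(s\otimes w_L^{\otimes c})$ extends to a map $\varepsilon^*j_!\mathbb S\to\nu^*j_*U$ on $\mathcal N'_{2,d}$. Indeed, along type I the source is extended by zero, and along type II the values are $N$-invariant. Since $\omega\in H^1(\overline{\mathcal A}_1,j_!\mathbb S)$, we obtain classes $Y_d'\in H^3(\mathcal A_2',j_*U)$ extending $Y_d$.

Let $\rho:U\to\mathrm{Sym}^{10}\Lambda_1$ be induced by the projection $\Lambda\to\Lambda_1$ and the identification $\wedge^2\Lambda_1=\mathbb C$. It is $\mathrm{SL}(\Lambda_0)$-invariant and $\mathrm{SL}(\Lambda_1)$-equivariant. We may therefore define
$$\phi:H^3(\mathcal A_2',j_*U)\to H^1(\mathcal A_1,\mathbb S),\qquad\phi(\alpha)=\int_{\overline{\mathcal A}_1}\rho(\iota^*\alpha).$$

*Step 1: the value of $\phi(Y'_d)$.* For $u=u_0+u_1$ and $v=v_0+v_1$, put $d_i=\langle u_i,v_i\rangle$. We claim that
$$\rho\,\mathrm{pr}\big(u^{10}\otimes(u\wedge v)^{\otimes c}\big)=P(d_0,d_1)\,u_1^{10},\tag{3}$$
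where $P$ is homogeneous of degree $c$ and $P(-1,1)=1$.

By the first fundamental theorem of invariant theory for $\mathrm{SL}_2\times\mathrm{SL}_2$, the left side is a combination of the $u_1^{10-i}v_1^i$ with coefficients in $\mathbb C[d_0,d_1]$. It has bidegree $(c+10,c)$ in $(u,v)$. This forces $i=0$ and $\deg P=c$. If $d_0+d_1=0$, the tensor already lies in $U$, and the left side is $d_1^cu_1^{10}$. This proves the claim.

Apply Lemma 2.3. By (3), piece (a) contributes zero, piece (b) contributes $-\frac1{24}P(0,d)T_d\omega$, and piece (c) contributes $P(d_0,d_1)\sigma_1(d_0)T_{d_1}\omega$. Hence $\phi(Y_d')=a_d(R)\,\omega$, where
$$R=\sum_{d_0\ge0,\ d_1\ge1}P(d_0,d_1)\,a_{d_0}(G_2)\,\tau(d_1)\,q^{d_0+d_1}.$$
Since $P\equiv(-d_0)^c$ modulo $d_0+d_1$, we have
$$R\in(-1)^c\Delta\cdot D^cG_2+D(\mathrm{QM}_{2c+12}).\tag{4}$$

*Step 2: $b^*Y_d'=d^{c+1}\tau(d)\,b^*Y_1'$.* The stack $\mathcal A_1$ has cohomological dimension one. So $H^3(\mathcal X_1,U^N)=H^1(\mathcal A_1,\bar U)$, where $\bar U$ is the space of coinvariants of $U^N$ under the $n_x$ with $x\in\Lambda_1$. The action is algebraic, so every $n_x$ with $x\in\Lambda_{1,\mathbb Q}$ acts trivially on $\bar U$.

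Type I branches contribute nothing, because $\omega$ has compact support. Fix a sublattice $\bar L\subset\Lambda_1$ of index $d$. The type II planes above it are the $n_x\bar L$ with $x$ in the dual lattice $\bar L^\vee$. They meet a fibre of $\mathcal X_1$ in the $d$ points of $\bar L^\vee/\Lambda_1$. Their coefficients all have the same image in $\bar U$, and $w_{\bar L}=d\,w_{\Lambda_1}$. Summing over $\bar L$ shows that $b^*Y'_d$ is the image of $d^{c+1}\mathrm{pr}(T_d\omega\otimes w_{\Lambda_1}^{\otimes c})$, as required.

*Step 3: if $\alpha|_{\mathcal A_2}=0$ and $b^*\alpha=0$, then $\phi(\alpha)=0$.* Use the triangle
$$j_*U\to Rj_*U\to R^1j_*U[-1].$$
The first condition says that $\alpha$ is the image of some $\beta\in H^1(\mathcal D,U_N)$. Let $\mathcal T\to\mathcal X_1$ be the circle bundle of the normal bundle of $b$. The second condition says that $b^*\beta$ is the integral along the circles of some $\tilde\beta\in H^2(\mathcal T,U)$.

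Because $\iota$ is transverse to $\mathcal D$, the class $\phi(\alpha)$ is a constant multiple of $\rho(\beta_0)$, where $\beta_0$ is the pullback of $\beta$ along the zero section. The map $\tilde\beta\mapsto\rho(\beta_0)$ is induced by a morphism $R\varpi_*U\to\mathbb S[-1]$, where $\varpi:\mathcal T\to\mathcal A_1$ is the projection.

The fibres of $\varpi$ are Heisenberg nilmanifolds. Their cohomology with coefficients in $U$ is the Lie algebra cohomology of the unipotent radical of the stabilizer of $\mathbb Qe$. For highest weight $(l_1,l_2)$, Kostant's theorem [Ko] gives the $\mathrm{SL}_2$-modules
$$\mathrm{Sym}^{l_2},\quad\mathrm{Sym}^{l_1+1},\quad\mathrm{Sym}^{l_1+1},\quad\mathrm{Sym}^{l_2}$$
in degrees $0,1,2,3$. Thus $R^1\varpi_*U\cong R^2\varpi_*U\cong\mathrm{Sym}^{c+11}$. This has no invariants, so $H^2(\mathcal T,U)=H^1(\mathcal A_1,R^1\varpi_*U)$. Every map of local systems $\mathrm{Sym}^{c+11}\to\mathbb S$ is zero. Hence $\rho(\beta_0)=0$.

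*Conclusion.* By Step 3, we can write $\phi(\alpha)=\phi_1(\alpha|_{\mathcal A_2})+\phi_2(b^*\alpha)$ with $\phi_1,\phi_2$ linear. Compose with a linear form taking $\omega$ to $1$. Steps 1 and 2 then give a linear form $\ell$ and a constant $\gamma$ such that
$$\sum_d\ell(Y_d)q^d=R-\gamma D^{c+1}\Delta.$$
The proposition follows from (4), Lemma 2.1 and Lemma 3.1(2). ∎

## 6. A functional in genus three

Keep $c\ge1$ and put $a=c+10$. Now $\Lambda=\Lambda_0\oplus\Lambda_1$ has rank six, and $U$ is the representation of $\mathrm{Sp}(\Lambda_1)$ from §5. Put
$$V=\Lambda^{\otimes2a},\qquad Z_d=\nu_*(w_L^{\otimes a})\in H^4(\mathcal A_3,V).$$

Define $\mu:V\to\mathrm{Sym}^{10}\Lambda_0\otimes U$ as follows. Project each of the first ten pairs of factors to $\Lambda_0\otimes\Lambda_1$, and each of the other $c$ pairs to $\wedge^2\Lambda_1$. Then symmetrize the ten copies of $\Lambda_0$ and the ten copies of $\Lambda_1$, and apply $\mathrm{pr}$. This map has two properties:

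- (i) it kills $\mathrm{SL}(\Lambda_0)$-invariant vectors;
- (ii) it kills the image of every equivariant map $\Lambda^{\otimes n}\to V$ with $n<2a$.

Property (ii) holds because the entries of the highest weight $(10;c+10,c)$ of the irreducible target sum to $2a$.

Using the invariant pairing on $\mathbb S$ and the compact support of $\omega$, define
$$\Psi:H^4(\mathcal A_3,V)\to H^3(\mathcal A_2,U),\qquad\Psi(\alpha)=\int_{\mathcal A_1}\langle\omega,\mu(\iota^*\alpha)\rangle.$$

**Lemma 6.1.** *Up to a sign independent of $d$,*
$$\Psi(Z_d)=\sum_{\substack{d_0+d_1=d\\ d_0,d_1\ge1}}\tau(d_0)\,Y_{d_1}.$$
*Moreover, $\Psi$ kills every class that vanishes on the locus of indecomposable principally polarized threefolds.*

*Proof.* Apply Lemma 2.3. In cases (a) and (b), $w_L$ is $\mathrm{SL}(\Lambda_0)$-invariant, so the contribution is zero by (i).

In case (c), let $u,v$ be an oriented basis of $\bar L$. The component of $w_L$ in $\wedge^2\Lambda_1$ is $w_{\bar L}$. Its component in $\Lambda_0\otimes\Lambda_1$ is $\varphi u\otimes v-\varphi v\otimes u$. Contraction with the latter is the map $-d_0\varphi^{-1}:\Lambda_0\to\bar L$, which is complex linear on this piece of the intersection. It carries $\omega_{\Lambda_0}$ to $\omega_M$, where $M=d_0\varphi^{-1}(\Lambda_0)$. Summing over the sheets gives $(T_{d_0}\omega)_{\bar L}$. Pushing forward from $\mathcal N_{2,d_1}$ gives $\tau(d_0)Y_{d_1}$.

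The decomposable locus has codimension two, and $\mathcal N_{3,1}=\mathcal A_1\times\mathcal A_2$ maps finitely and birationally onto it. By comparison of top-degree Borel–Moore homology, a degree four class supported there is $\nu_*s$ for a flat section $s$ of $V$ on $\mathcal N_{3,1}$. For $d=1$ only cases (a) and (b) occur. In both, the value of $s$ is invariant under $\mathrm{Sp}(L)\times\mathrm{Sp}(L^\perp)$, which contains $\mathrm{SL}(\Lambda_0)$. So $\Psi(\nu_*s)=0$ by (i). ∎

Let $t:\mathcal M_3^{ct}\to\mathcal A_3$ be the Torelli map on curves of compact type. It is proper of degree two, and the preimage of the indecomposable locus is $\mathcal M_3$.

Call a class in $H^i(\mathcal M_3,\Lambda^{\otimes n})$ *good* if it extends to $\mathcal M_3^{ct}$ and $i\equiv n\pmod2$. Good classes are closed under cup products and equivariant maps of coefficients. For a good class $\alpha\in H^4(\mathcal M_3,V)$ with extension $\tilde\alpha$, put
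$$\Phi(\alpha)=\Psi(t_*\tilde\alpha).$$
By Lemma 6.1 this is independent of the extension. Also $\Phi(t^*Z_d)=2\Psi(Z_d)$.

**Lemma 6.2.** *Suppose $\alpha\in H^4(\mathcal M_3,V)$ is the image, under an equivariant map of coefficients, of a product of two good classes of positive degree. Then $\Phi(\alpha)=0$.*

*Proof.* Consider the gluing map from $F_1=\mathcal M_{1,1}\times\mathcal M_{2,1}^{ct}$ to $\mathcal M_3^{ct}$.

*Claim.* If $\beta\in H^i(\mathcal M_3^{ct},\Lambda^{\otimes n})$ with $i\le3$ and $i\equiv n\pmod 2$, then $\beta|_{F_1}$ has Künneth degree zero on $\mathcal M_{1,1}$.

The other Künneth components lie in groups
$$H^1(\mathcal A_1,\Lambda_0^{\otimes n_0})\otimes H^{i-1}(\mathcal M_{2,1}^{ct},\Lambda_1^{\otimes n_1}),\qquad n_0+n_1=n.$$
The first factor vanishes unless $n_0$ is even, so assume $n_1\equiv i$. The Leray spectral sequence of the universal curve $\pi:\mathcal M_{2,1}^{ct}\to\mathcal M_2^{ct}\cong\mathcal A_2$ computes the second factor from the groups
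$$H^s(\mathcal A_2,R^r\pi_*\mathbb C\otimes\Lambda_1^{\otimes n_1}),\qquad r+s=i-1\le2.$$
The hyperelliptic involution acts on these coefficients by $(-1)^{r+n_1}=(-1)^{s+1}$. So only $s=1$ can contribute. Then $r\le1$, and the coefficients come from an algebraic representation of $\mathrm{Sp}_4$. But $H^1(\mathrm{Sp}_4(\mathbb Z),M)=0$ for every such representation $M$, by Raghunathan's theorem [Ra] (see also [P1, Theorem 2.1]). This proves the claim.

Choose $\tilde\alpha$ by extending the two factors. By the claim, $\tilde\alpha|_{F_1}$ has Künneth degree zero on $\mathcal M_{1,1}$.

The fibre product of $t$ and $\mathcal A_1\times\mathcal A_2\to\mathcal A_3$ parametrizes curves with a chosen genus one component. That component has one or two nodes. So the fibre product is covered by proper maps from $F_1$ and from
$$F_2=\mathcal M_{1,2}^{ct}\times\mathcal M_{1,1}\times\mathcal M_{1,1},$$
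with the chosen component coming from the first factor. These stacks have dimensions five and four. The refined intersection class has dimension four. It is therefore the sum of the images of a divisor class $\zeta$ on $F_1$ and a rational multiple $\gamma[F_2]$. Writing $p_i:F_i\to\mathcal A_1\times\mathcal A_2$, we get
$$\iota^*t_*\tilde\alpha=p_{1*}(\zeta\cdot\tilde\alpha|_{F_1})+\gamma\,p_{2*}(\tilde\alpha|_{F_2}).$$

The class $\tilde\alpha|_{F_1}$ has $\mathrm{SL}(\Lambda_0)$-invariant coefficients, so $\mu$ kills the first term.

The gluing map of $F_2$ factors through $F_1$ in two ways, one for each elliptic tail. Hence $\tilde\alpha|_{F_2}$ has Künneth degree zero on both tails. The map $p_2$ factors through the proper map $F_2\to\mathcal A_1^3$ of relative dimension one. The pushforward to $\mathcal A_1^3$ has degree two, all of it on the first factor. It vanishes because $\mathcal A_1$ has cohomological dimension one. ∎

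## 7. Pointed curves of genus three

For a smooth stack $X$, let $H^*_{\rm pur}(X)=\bigoplus_kW_kH^k(X)$. This ring is the image of the cohomology of a smooth compactification, and it contains all algebraic classes. If $Z\subset X$ is closed and $\tilde Z\to Z$ is proper and surjective with $\tilde Z$ smooth, then
$$H^*_{\rm pur}(\tilde Z)\to H^*_{\rm pur}(X)\to H^*_{\rm pur}(X\setminus Z)\to0\tag{5}$$
is exact. This follows from [De, 8.2.8] after compactifying. Define the graded ring
$$Q_{g,n}=H^*_{\rm pur}(\mathcal M_{g,n})\big/(\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots).$$
Tautological classes of positive degree vanish in $Q_{g,n}$.

**Proposition 7.1.** *There is a linear map $Q_{3,2a}^{2a+4}\to H^3(\mathcal A_2,U)$ that takes $[\mathcal H_{3,a,d}]$ to $\sum_{d_0+d_1=d}\tau(d_0)Y_{d_1}$ for every $d$.*

*Proof.* Let $\mathcal C=\mathcal M_{3,1}$. Write $\pi$ for the projection of any fibre power $\mathcal C^n$ to $\mathcal M_3$.

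The cocycle $\Lambda\rtimes\mathrm{Sp}(\Lambda)\to\Lambda$ defines a class in $H^1(\mathcal X_3,\Lambda)$. The section $4y-K_C$ of the Jacobian extends over $\mathcal M_{3,1}^{ct}$. Let $\eta$ be one quarter of the pullback of the class along this section. On each smooth curve $C$, it restricts to the identity element of $H^1(C)\otimes H_1(C)$. Let $\eta_i$ be its pullback from the $i$-th factor of $\mathcal C^n$.

If $\alpha\in H^*_{\rm pur}(\mathcal C^n)$ has even degree, then every class
$$\pi_*(\alpha\,\eta_{i_1}\cdots\eta_{i_r})\in H^*(\mathcal M_3,\Lambda^{\otimes r})\tag{6}$$
is good. The parity condition is clear. To extend the class, pull $\alpha$ back to the space of curves with rational tails, which is proper and birational over $\mathcal C^n$. Then extend to $\mathcal M_{3,n}^{ct}$ by purity, multiply by the $\eta_i$, and push forward to $\mathcal M_3^{ct}$.

For $\alpha\in H^{2a+4}_{\rm pur}(\mathcal C^{2a})$, put
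$$\Pi(\alpha)=\pi_*(\alpha\,\eta_1\cdots\eta_{2a})\in H^4(\mathcal M_3,V).$$
We show that $\Phi\circ\Pi$ factors through $Q_{3,2a}$. By (5), we must treat the classes $\kappa_i\beta$, the classes $\psi_i\beta$, and the pushforwards of classes $\beta$ from diagonals, with $\beta$ pure in each case. We may take the $\kappa_i$ to be pulled back from $\mathcal M_3$.

On $\mathcal M_3$ we have $\kappa_i=0$ for $i\ge2$ [Lo]. The class $\Pi(\kappa_1\beta)$ is a product of two good classes of degree two, so Lemma 6.2 applies.

In the other two cases, first integrate out the points that are not involved. Up to sign and a permutation of tensor factors, $\Pi(\alpha)$ becomes $\pi_*(\xi\beta')$ for a class $\beta'$ on $\mathcal C$. Here $\xi=\psi\eta$ in the case of $\psi_i$, and $\xi=\eta\eta$ in the case of a diagonal. By Leray–Hirsch,
$$\beta'=\pi^*\beta_0+\langle\eta,\pi^*\beta_1\rangle+\psi\,\pi^*\beta_2,$$
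where the bracket contracts a tensor factor. Up to signs,
$$\pi_*\beta'=4\beta_2,\qquad\pi_*(\eta\beta')=\beta_1+\pi_*(\psi\eta)\beta_2,$$
$$\pi_*(\psi\beta')=4\beta_0+\langle\pi_*(\psi\eta),\beta_1\rangle+\kappa_1\beta_2.$$
The left sides have the form (6). So $\beta_2$, $\beta_1$ and $\beta_0$ are good. Now
$$\pi_*(\xi\beta')=\pi_*(\xi)\beta_0+\langle\pi_*(\xi\eta),\beta_1\rangle+\pi_*(\xi\psi)\beta_2.$$
For $\xi=\psi\eta$, the first factors have degrees $1,2,3$, and Lemma 6.2 kills all three terms. For $\xi=\eta\eta$, they have degrees $0,1,2$, and Lemma 6.2 kills the last two. The first term is then an invariant tensor times a good class with coefficients in $\Lambda^{\otimes(2a-2)}$, so it is killed by property (ii) of $\mu$. Thus $\Phi\circ\Pi$ factors through $Q_{3,2a}$.

Finally, $[\mathcal H_{3,a,d}]$ extends to $\mathcal C^{2a}$ as the pushforward from $\mathcal H_{3,0,d}\times_{\mathcal M_3}\mathcal C^{2a}$ of the product of the divisors $\{f(y_{2i-1})=f(y_{2i})\}$. The fibre integral of this product against $\eta_1\cdots\eta_{2a}$ has degree zero, so it can be computed one curve at a time. Each divisor gives, up to a fixed sign, the bilinear form
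$$(\beta,\beta')\mapsto\int_Ef_*\beta\cup f_*\beta'$$
on $H^1(C)$. This form is $w_L$, where $L$ is the image of the transfer $H_1(E)\to H_1(C)$. By the transversality in §2.1, $\Pi$ takes the extension to $\pm t^*Z_d$. Now apply Lemma 6.1 and rescale. ∎

## 8. Lowering the genus

Let $g\ge4$. Let $\mathcal M'\subset\overline{\mathcal M}_{g,n}$ be the open substack of irreducible curves with at most one node, and let $\xi:\mathcal M_{g-1,n+2}\to\mathcal M'$ be the gluing map.

Given a pure class on $\mathcal M_{g,n}$, extend it to a pure class on $\mathcal M'$ and pull back by $\xi$. By (5) and the self-intersection formula, the result is well defined up to $\psi_{n+1}+\psi_{n+2}$ times a pure class. The $\psi$ and $\kappa$ classes pull back to $\psi$ and $\kappa$ classes. We obtain a ring homomorphism
$$\partial:Q_{g,n}\to Q_{g-1,n+2}.$$

**Proposition 8.1.** *For $n\ge2m$, the map $\partial$ takes the pullback of $[\mathcal H_{g,m,d}]$ to the pullback of $[\mathcal H_{g-1,m+1,d}]$, where the two new points form the additional pair.*

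*Proof.* Let $\mathcal G\to\mathcal A_g'$ be the universal semiabelian scheme [FC]. Over a point $(B,x)\in\mathcal X_{g-1}$, its fibre is the extension of $B$ by $\mathbb G_m$ classified by $x$. So there is a smooth map $b^*\mathcal G^m\to\mathcal X_{g-1}^{m+1}$.

The generalized Jacobian extends $\mathrm{aj}$ to a map $\mathcal M'\to\mathcal G^m$. Its composite with $\xi$ lifts to $b^*\mathcal G^m$. The induced map to $\mathcal X_{g-1}^{m+1}$ is again $\mathrm{aj}$, because the extension class is the difference of the two preimages of the node.

Let $\mathcal K'$ be the closure of $\mathcal K_{g,m,d}$ in $\mathcal G^m\times_{\mathcal A'_g}\mathcal N'_{g,d}$. We describe it in the charts of §2.3. Let $\tilde{\mathcal G}$ be the quotient of $\mathbb C^g$ by the periods $\mathbb Ze\oplus\Lambda_1$. This family is independent of $q_0$. The map $\tilde{\mathcal G}\to\mathcal G$ is a local isomorphism, and an isomorphism along $q_0=0$.

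For $L$ of type II, the homomorphism $\tilde{\mathcal G}\to E^\vee$ induced by $f_L$ equals the composite
$$\tilde{\mathcal G}\to B\xrightarrow{f_{\bar L}}E^\vee,$$
since the two agree on $H_1$. Its kernel is independent of $q_0$.

For $L$ of type I, the map $f_L$ sends $\mathbb Ze\oplus\Lambda_1$ nontrivially into the annihilator of $L\cap\mathbb Qe$ in $H_1(E^\vee)$. This annihilator is generated by the vanishing cycle. It gives a presentation $E^\vee=\mathbb C^*/q_E^{\mathbb Z}$, where $q_E\to0$ at the boundary. So $f_L$ lifts to a nontrivial character $\chi_L$ of $\tilde{\mathcal G}$, independent of $q_0$. The choice of $e$ and the orientation of $L$ determine $\chi_L$ uniquely. The kernel of $\tilde{\mathcal G}\to E^\vee$ is $\bigcup_{i\in\mathbb Z}\{\chi_L=q_E^i\}$, and only the term $i=0$ approaches the boundary fibre.

Hence $\mathcal K'$ is smooth over $\mathcal N'_{g,d}$, and the pullback of its class to $b^*\mathcal G^m$ is a sum of terms of the two types. By Lemma 2.2, the type II term is the pullback of $[\mathcal K_{g-1,m+1,d}]$, with multiplicity one. The type I terms are multiples of pushforwards of the loci
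$$\{\chi_L(x_1)=\dots=\chi_L(x_m)=1\}\subset\mathcal G^m|_Z,$$
where $Z$ is a finite cover of a torsion multisection of $\mathcal X_{g-1}$.

If $m\ge1$, these loci have class zero, because they are cut out transversally by global functions.

Suppose $m=0$. The operator $[r]_*$ is invertible on $H^*(\mathcal X_{g-1})$ and fixes the class of the zero section. For suitable $r$ it takes $[Z]$ to a multiple of that class. So $[Z]$ is a multiple of $\theta^{g-1}$. The pullback of $\theta$ to $\mathcal M_{g-1,n+2}$ is $\frac12(\psi_{n+1}+\psi_{n+2})$ [Ha]. Thus the type I terms vanish in $Q_{g-1,n+2}$.

The proposition now follows from (1). ∎

**Proof of Theorem B.** Put $a=g+m-3$ and $c=a-10\ge1$. Applying Proposition 8.1 a total of $g-3$ times, we reach the pullback of $[\mathcal H_{3,a,d}]$ in $Q_{3,n'}$, where $n'=n+2g-6\ge2a$.

If $n'>2a$, consider the boundary divisor on which an unpaired point collides with a paired point $y_1$. Its interior is $\mathcal M_{3,n'-1}$, with normal class $-\psi_1$. The construction of $\partial$, applied to this divisor, gives a left inverse to the pullback $Q_{3,n'-1}\to Q_{3,n'}$. So we may assume $n'=2a$.

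Proposition 7.1 now takes the generating series of our classes to $\Delta\cdot\sum_dY_dq^d$. Since $a_1(F)=0$, the quotient $F/\Delta$ is a cusp form of weight $2g+2m-12=2c+14$. By Proposition 5.1, some linear form takes $\sum_dY_dq^d$ to $F/\Delta$.

The composite is a linear form on pure cohomology with the required values. It kills tautological classes because it factors through $Q_{g,n}$. Extend it linearly to the whole cohomology group. ∎

**Proof of Theorem A.** Apply Theorem B to $F=\Delta^2E_{2g+2m-24}$, which has $a_2(F)\neq0$. For the final assertion, the case $g=12$ is [vZ, Theorem 2]. The class vanishes for $g\le11$ and $g=13$ by [GGI]. ∎

**Proof of Corollary C.** The class $\lambda_{g-1}$ vanishes on $\mathcal M_g$ [Lo], and $\mathcal H_{g,0,1}$ is empty. By (1) and the modularity theorem, $\sum_d[\mathcal H_{g,0,d}]q^d$ is a cusp form of weight $2g$ with vanishing first coefficient.

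Put $s=\dim S_{2g}$. The functionals $a_1,\dots,a_s$ form a basis of the dual of $S_{2g}$. Hence the classes with $2\le d\le s$ span. They are independent modulo tautological classes by Theorem B when $g\ge14$, and by [vZ] when $g=12$. In all other genera $s\le1$. This proves (1).

If $g\ge6d+2$, then $s\ge d$, which gives the first assertion of (2). Covers with fewer than $2g-2$ branch points have smaller dimension, so simply branched covers are dense in $\mathcal H_{g,0,d}$. Lian's admissible cover cycle therefore restricts on $\mathcal M_g$ to a positive multiple of $[\mathcal H_{g,0,d}]$, and so it is nontautological.

For (3), the results of [FT] leave only $g=13,14,15$. Apply Theorem B with $(g,m)=(13,1)$, $(14,0)$ and $(15,0)$. ∎
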